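# The Volume Conjecture for all hyperbolic Dehn-filled 3-manifolds along the twist knots and the Whitehead link

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Chen–Yang volume conjecture for every closed hyperbolic 3-manifold obtained by Dehn filling the Whitehead link, with no condition on the two rational slopes. This includes every hyperbolic surgery on every twist knot, as well as the Weeks manifold. We also identify the leading coefficient in terms of the adjoint Reidemeister torsion. The proof deforms the contour of integration by Morse theory and follows the dominant saddle point as the cone angles grow from $0$ to $2\pi$.

## 1. Introduction

Kashaev [K] and Murakami–Murakami [MM] conjectured that the colored Jones polynomials of a hyperbolic link, at suitable roots of unity, grow exponentially at a rate given by its volume. Chen and Yang [CY] found a counterpart for a closed oriented hyperbolic 3-manifold $M$. Write $\mathrm{RT}_r(M)$ and $\mathrm{TV}_r(M)$ for its Reshetikhin–Turaev and Turaev–Viro invariants at $e^{2\pi i/r}$, with $r$ odd, and put
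$$\mathrm{CV}(M)=\mathrm{Vol}(M)+i\,\mathrm{CS}(M)\mod \pi^2i .$$

**Conjecture 1.1 (Chen–Yang).** *As $r\to\infty$, $\frac{2\pi}{r}\log \mathrm{TV}_r(M)\to\mathrm{Vol}(M)$ and, for suitable arguments, $\frac{4\pi}{r}\log \mathrm{RT}_r(M)\to\mathrm{CV}(M)$.*

Ohtsuki [O2] and Gang–Romo–Yamazaki [GRY] further predicted that the leading coefficient is given by the adjoint twisted Reidemeister torsion $\mathrm{Tor}(M)$.

For the figure-eight knot, the conjecture was proved by Ohtsuki [O2] for integral slopes and by Wong–Yang [WY1] for rational slopes. Chen–Zhu [CZ2] treated large integral surgeries on twist knots with many twists. Ge–Meng–Wang–Yang [GMWY] treated $(p,q)$ surgery on the twist knot $\mathcal K_{p'}$ when both $|p|+|q|$ and $|p'|$ are sufficiently large. Recently Shen [S] and Meng–Wu–Yang–Yang [MWYY] treated integral fillings of fundamental shadow links that are long, or have almost maximal volume. To our knowledge, all earlier results beyond the figure-eight knot need a largeness hypothesis of this kind.

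We remove both hypotheses of [GMWY], and allow an arbitrary slope in place of the twisting.

**Theorem 1.1.** *Let $M$ be any closed hyperbolic manifold obtained by Dehn filling both components of the Whitehead link. There are a representative of $\mathrm{CV}(M)$ and an eighth root of unity $\zeta$ such that, for odd $r\to\infty$,*
$$\mathrm{RT}_r(M)=\frac{\zeta}{\sqrt{\mathrm{Tor}(M)}}\;e^{\frac r{4\pi}\mathrm{CV}(M)}\Big(1+O\Big(\frac1r\Big)\Big).$$

In our normalization $\mathrm{TV}_r(M)=2^{b_2(M)-1}|\mathrm{RT}_r(M)|^2$, where $b_2$ is the second $\mathbb Z_2$-Betti number (see [GMWY, §1]). This gives the following.

**Theorem 1.2.** *For the same manifolds,*
$$\mathrm{TV}_r(M)=\frac{2^{b_2(M)-1}}{|\mathrm{Tor}(M)|}\;e^{\frac r{2\pi}\mathrm{Vol}(M)}\Big(1+O\Big(\frac1r\Big)\Big).$$

**Corollary 1.1.** *Conjecture 1.1 holds for every hyperbolic Dehn surgery on every twist knot, and for the Weeks manifold.*

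The proofs in [WY1, GMWY] estimate Fourier coefficients one at a time, using concavity of the potential function. For short slopes the saddle point need not lie in the region of concavity. We instead move all Fourier modes together, as one singular chain with coefficients in a ring of rational functions. The chain can be pushed down until it meets a critical point. Volume rigidity and a continuity argument then decide which critical point this is.

Several ingredients are due to others. Deforming the cone angles of relative invariants is the program of Wong–Yang [WY2], and the Morse-theoretic view of such integrals is that of Witten [W]. Identity (4.2) is a form of [GMWY, Lemma 2.2]. The sister symmetry comes from Hodgson–Meyerhoff–Weeks [HMW] and [GMWY, §5.3]. The oddness in Proposition 3.1 plays the role of the "big cancellation" of Chen–Zhu [CZ1].

**Outline of the proof.** Section 2 collects background. In Section 3 we write $\mathrm{RT}_r(M)$ as one value of a family of sums $Z(\kappa)$, where $2\kappa_1,2\kappa_2$ play the role of cone angles. In Section 4 we turn $Z(\kappa)$ into an integral. In Section 5 we classify the critical points of large volume along a path from $\kappa=(0,0)$ to $\kappa=(\pi,\pi)$. In Section 6 we carry the asymptotics along this path. Section 7 discusses what remains open, and the Appendix computes the torsion.

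## 2. Preliminaries

Throughout, $r$ is odd, $h=2\pi/r$ and $\Gamma=h(\mathbb Z+\frac12)$. Note that $\pi\in\Gamma$.

### 2.1. Reshetikhin–Turaev invariants

We use the Kauffman bracket at $e^{\pi i/r}$. Let $e_n$ be the Chebyshev elements, and put
$$[N]=\frac{\sin Nh}{\sin h},\qquad \mu_r=\frac{\sin h}{\sqrt r},\qquad \omega_r=\sum_{N=1}^{r-1}(-1)^{N-1}[N]e_{N-1}.$$
If $M$ is surgery on a framed link of signature $\varsigma$, then
$$\mathrm{RT}_r(M)=2\mu_r\langle\mu_r\omega_r,\dots,\mu_r\omega_r\rangle\,\langle\mu_r\omega_r\rangle_{U_+}^{-\varsigma},$$
where $U_+$ is the $1$-framed unknot. This is the normalization of [MWYY], and twice that of [GMWY].

We write $\doteq$ for equality up to a factor $\exp\big(\frac{\pi i}4(n_1r+n_2)+\frac{ic}r\big)$, with $n_1,n_2\in\mathbb Z$ and $c\in\mathbb R$ depending only on the surgery presentation. A Gauss sum gives $\langle\mu_r\omega_r\rangle_{U_+}\doteq1$.

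As in [WY1], we orient $\mathbb H^3$ so that cusp shapes of links (longitude over meridian) have positive imaginary part. We normalize $\mathrm{CS}$ so that $\mathrm{CV}$ is given by the holomorphic formula of Neumann–Zagier and Yoshida.

### 2.2. Lobachevsky and Bloch–Wigner functions

The Lobachevsky function $\Lambda$ extends holomorphically to $\mathbb C\setminus((-\infty,0]\cup[\pi,\infty))$, with $\Lambda'(u)=-\log(2\sin u)$. The Bloch–Wigner function $D$ is continuous on $\mathbb{CP}^1$ and satisfies
$$D(\bar z)=D(1/z)=-D(z),\qquad |D|\le v_3=1.0149\ldots,\qquad 4D(i)=v_8=3.6638\ldots$$
Moreover $dD(z)=\eta(z,1-z)$, where $\eta(f,g)=\log|f|\,d\arg g-\log|g|\,d\arg f$. It follows that on a non-real ray from $0$, $|D(z)|$ is a strictly decreasing function of $\big|\log|z|\big|$.

For $u=\xi+i\tau$ put
$$\sigma(u)=\operatorname{Im}\mathrm{Li}_2(e^{2i\xi-2|\tau|})+(\pi-2\xi)|\tau| .$$
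This is the continuous extension of $2\operatorname{Re}\Lambda$ to $\mathbb C$. Away from $\pi\mathbb Z$, differentiation gives
$$\partial_\xi\sigma=-2\log|2\sin u|,\qquad \tau\,\partial_\tau\sigma=\sigma-D(e^{2iu}).\tag{2.1}$$

### 2.3. Quantum dilogarithm functions

Let $S(u)=S_2(u+\frac h2\mid h,\pi)$ be the double sine function [KuK]. Its zeros are $-\frac h2-mh-n\pi$ and its poles are $\pi+\frac h2+mh+n\pi$, for integers $m,n\ge0$. It satisfies
$$S(u-\tfrac h2)=2\sin u\;S(u+\tfrac h2),\qquad S(u)=2\cos\tfrac{\pi u}h\;S(u+\pi),\qquad S(u)S(\pi-u)=1.\tag{2.2}$$

**Lemma 2.1.** *Locally uniformly,*

1. *$S(u)=e^{\Lambda(u)/h}(1+O(h))$ on $\mathbb C\setminus((-\infty,0]\cup[\pi,\infty))$;*
2. *$|S(u)|\le e^{\frac r{4\pi}(\sigma(u)+o(1))}$ on $\mathbb C\setminus[\pi,\infty)$.*

*Proof.* On $0<\operatorname{Re}u<\pi$, (1) is the standard expansion of Faddeev's quantum dilogarithm [O1, Proposition A.1]. The first equation in (2.2) moves any other $u$ into this strip, at the cost of a midpoint Riemann sum for $\log(2\sin u)$. Off the real axis this proves (1). Near $(-\infty,0]$, bound $\log|2\sin u|$ above by the continuous function $\max(\log|2\sin u|,-n)$ and let $n\to\infty$. This proves (2). ∎

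### 2.4. Dehn filling along the Whitehead link

Theorem 1.1 is unaffected by reversing orientation. So we take the Whitehead link $\mathcal W$ for which $+1$ surgery on one component gives a trefoil and $-1$ surgery gives the figure-eight knot. Let
$$M=\mathcal W(p_1/q_1,\,p_2/q_2),\qquad q_j>0,\quad \gcd(p_j,q_j)=1,$$
be hyperbolic. Surgeries on twist knots are the case $p_2=\pm1$. By [MP], neither slope lies in $\{0,1,2,3,4\}$, and the slopes are not both $-2$. Put
$$c_0=v_3\ \text{ if one slope is }-2,\qquad c_0=0\ \text{ otherwise.}$$

We may assume that one of the following holds:

* **(I)** $\mathrm{Vol}(M)\ge v_3$ and $\mathrm{Vol}(M)>c_0$;
* **(II)** $p_1/q_1=5$ and $c_0=0$.

Indeed, (I) holds if $\mathrm{Vol}(M)>v_3$. By [GHMTY], the only closed orientable hyperbolic 3-manifolds of volume at most $1.01749$ are the Weeks manifold, the Meyerhoff manifold and Vol3. The first two are $\mathcal W(5,5/2)$ and $\mathcal W(5,-1)$, and these presentations satisfy (II). The third has volume $v_3$ and homology $\mathbb Z_3\oplus\mathbb Z_6$ [JR]. So neither of its slopes can be $-2$, and it satisfies (I). This is our only use of the computer-assisted result [GHMTY].

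## 3. Computation of the Reshetikhin–Turaev invariants

It is convenient to compute the complex conjugate of $\mathrm{RT}_r(M)$. Let $z=(\theta,x_1,x_2)$ and $\Phi_\theta(x)=S(\theta+x)S(\theta-x)$. For $\kappa\in\mathbb R^2$ define
$$Q_\kappa(z)=\frac{\theta^2+\pi\theta}2-\sum_{j=1}^2\frac{p_jx_j^2-2\kappa_jx_j+\tilde p_j\kappa_j^2}{2q_j},$$
$$F_\kappa(z)=e^{-i\theta+iQ_\kappa(z)/h}\,S(\theta)\,S(\pi-2\theta+\tfrac h2)\,\Phi_\theta(x_1)\,\Phi_\theta(x_2).$$
Here $\tilde p_j$ is an inverse of $p_j$ modulo $q_j$, fixed in the proof below. For $\kappa\in\Gamma^2$ put
$$Z(\kappa)=r^{-3/2}\sum_{\theta\in h\mathbb Z\cap(0,\pi)}\ \ \sum_{x_j\in\Gamma\cap(-\pi,(2q_j-1)\pi)}F_\kappa(z),$$
where $\theta$ is substituted before $x_j$.

**Proposition 3.1.** *We have*
$$\overline{\mathrm{RT}_r(M)}\doteq \frac{2}{\sqrt{q_1q_2}}\,Z(\pi+h,\pi+h).$$
*Moreover, $Z$ changes sign under each reflection $\kappa_j\mapsto2\pi-\kappa_j$.*

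*Proof.* Put $x_j=hN_j-\pi$ and $\mathcal J(x_1,x_2)=\overline{\langle e_{N_1-1},e_{N_2-1}\rangle}_{\mathcal W}$. Let
$$(n)!=\prod_{k=1}^n2\sin kh,\qquad P_n(x)=\prod_{|k|\le n}2\sin(x+kh).$$
Habiro's formula [H] for $+1$ surgery on one component of the Borromean rings reads
$$\mathcal J=\frac{(-1)^{N_1+N_2}}{2\sin h}\sum_{n=0}^{(r-3)/2}i^ne^{ihn(n+3)/2}\frac{(n)!}{(2n+1)!}P_n(hN_1)P_n(hN_2).\tag{3.1}$$
The terms with $2n+1\ge r$ have been omitted, since they contain a double zero over a simple zero. Formula (3.1) extends $\mathcal J$ to a function on $\Gamma^2$ which is even and $2\pi$-antiperiodic in each variable.

Put $\theta=\pi-h(n+\frac12)\in h\mathbb Z$. By (2.2),
$$\frac{(n)!}{(2n+1)!}=\frac{(-1)^{(r+1)/2}}2S(\theta)S(\pi-2\theta+\tfrac h2),\qquad P_n(x)=(-1)^{\theta/h}\,2\cos\frac{\pi x}h\;\Phi_\theta(x-\pi).\tag{3.2}$$
Also $i^ne^{ihn(n+3)/2}\doteq e^{-i\theta+i(\theta^2+\pi\theta)/2h}$. Hence
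$$\mathcal J\doteq\frac1{\sin h}\sum_\theta e^{-i\theta+i(\theta^2+\pi\theta)/2h}S(\theta)S(\pi-2\theta+\tfrac h2)\Phi_\theta(x_1)\Phi_\theta(x_2).\tag{3.3}$$

Now consider one component. Write $p/q=d_k-1/(d_{k-1}-\cdots-1/d_1)$ with $d_1,\dots,d_{k-1}\ge2$, and replace the surgery by integral surgery on a chain of unknots. Summing over colors applies the operator $\mathsf S\mathsf T^{d_1}\cdots\mathsf S\mathsf T^{d_k}$ and evaluates at $N=1$. Here $\mathsf T$ is the conjugate framing factor, and $\mathsf S$ has matrix $\mu_r(-1)^{N+N'}[NN']$. On even antiperiodic functions on $\Gamma$,
$$\mathsf Tf(x)\doteq e^{-ix^2/2h}f(x),\qquad \mathsf Sf(\kappa)\doteq r^{-1/2}\sum_{x\in\Gamma/2\pi\mathbb Z}e^{i\kappa x/h}f(x).$$

Identify $f$ with the distribution $\sum f(x)\delta_x$. By Poisson summation, $\mathsf S$ is then the Fourier transform with kernel $(2\pi h)^{-1/2}e^{i\kappa x/h}$. Gaussian integration shows that the composite has kernel
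$$\doteq(2\pi hq)^{-1/2}e^{-i(px^2-2\kappa x+\tilde p\kappa^2)/2qh},\qquad p\tilde p\equiv1 \pmod q.$$
The product of this kernel with $f(x)$ is multiplied by $-e^{ir\kappa}$ under $x\mapsto x+2\pi q$. So Poisson summation gives
$$(\mathsf S\mathsf T^{d_1}\cdots\mathsf S\mathsf T^{d_k}f)(\kappa)\doteq(rq)^{-1/2}\sum_{x\in\Gamma/2\pi q\mathbb Z}e^{-i(px^2-2\kappa x+\tilde p\kappa^2)/2qh}f(x).$$
Apply this to (3.3) in both variables and multiply by $2\mu_r$. The result is again even and antiperiodic, which gives both assertions. ∎

## 4. Integral representation

From now on $r$ stays in a fixed class modulo $4$, and constants may depend on this class.

### 4.1. Potential functions and levels

Let $f$ range over the six affine forms $\theta,\ \pi-2\theta,\ \theta\pm x_1,\ \theta\pm x_2$. We call the complex hyperplanes $\{f\in\pi\mathbb Z\}$ the *walls*. Put
$$y=\operatorname{Im}z,\qquad b=e^{2i\theta},\qquad a_j=e^{2ix_j},\qquad L_j=\frac{\sin(\theta+x_j)}{\sin(\theta-x_j)}=\frac{1-a_jb}{a_j-b},$$
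$$\mathcal D=\sum_fD(e^{2if})=D(b)-D(b^2)+\sum_j\big(D(a_jb)+D(b/a_j)\big).$$

Let $\mathcal R$ be the ring of Laurent polynomials in $e^{ir\theta},e^{irx_1},e^{irx_2}$, with coefficients independent of $r$, and with all $1\pm e^{irf}$ inverted. Let $\mathcal R_z$ be the subring in which $1\pm e^{irf}$ is inverted only when $\operatorname{Im}f(z)\ne0$.

Given $z$, put $k_f=\lfloor\operatorname{Re}f(z)/\pi\rfloor$. In $F_\kappa$, subtract $k_f\pi$ from the argument of the factor $S$ belonging to $f$, and multiply by $e^{i\pi k_ff/h}$. By (2.2) the result is $u_zF_\kappa$, for a unit $u_z$ of $\mathcal R$. Call $R\in\mathcal R$ *regular at $z$* if $R\in u_z\mathcal R_z$. This is an open condition on $z$, and it implies that $RF_\kappa$ is holomorphic near $z$ for large $r$. By (2.2):

> $(\ast)$ Regularity persists along a path on which the signs of all $\operatorname{Im}f$ are constant, provided $k_f$ does not increase for those $f$ with $\operatorname{Im}f=0$.

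For a Laurent polynomial put
$$\deg_y\sum_m c_me^{irm\cdot z}=\max_{c_m\neq0}(-4\pi m\cdot y),$$
and extend this to quotients by subtraction. The *level* of $R\neq0$ is the continuous function
$$H_R(z)=\deg_yR+\sum_f\sigma(f(z))-2\operatorname{Im}Q_\kappa(z).$$
It satisfies $H_{R+R'}\le\max(H_R,H_{R'})$. By Lemma 2.1, on a compact set where $R$ is regular,
$$|RF_\kappa|\le e^{\frac r{4\pi}(H_R+o(1))}.\tag{4.1}$$
By (2.1), off the walls and for every $R$,
$$y\cdot\partial_yH_R=H_R-\mathcal D,\tag{4.2}$$
$$\frac{\partial H_R}{\partial\operatorname{Re}x_j}=g_j,\qquad\text{where } g_j=-\frac1{q_j}\log\big|a_j^{p_j}L_j^{2q_j}\big|.\tag{4.3}$$

The *potential function* is
$$V=\sum_f\Lambda(f)+iQ_\kappa .$$
Two of its branches differ by $2\pi i\,m\cdot z$, with $m\in\mathbb Z^3$, plus a constant in $\pi^2i\mathbb Z$. On a small ball $U$ off the walls, choose a branch and put $V_m=V+2\pi i\,m\cdot z$. Multiplying the unit $u$ of the center of $U$ by monomials and constants, we obtain units $R_m$, the *modes* of $U$, with
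$$R_mF_\kappa=\alpha\, e^{V_m/h}(1+O(h)),\qquad \alpha^{-2}=i(1-b^2).\tag{4.4}$$
We write $H_m=H_{R_m}=2\operatorname{Re}V_m$. At each $z\in U$ the regular elements are exactly $R_m\mathcal R_z$.

A *critical point* is a point off the walls at which $dV_m=0$ for some $m$. By (4.2), its level $H_m$ equals $\mathcal D$.

Finally let
$$Y=\mathbb C^3/(\pi\mathbb Z\times2\pi q_1\mathbb Z\times2\pi q_2\mathbb Z).$$
By (2.2), translation by a period carries $RF_\kappa$ to $R'F_\kappa$, with $R'\in\mathcal R$ independent of $\kappa\in\Gamma^2$. It preserves regularity and levels. So we regard $\mathcal R$ as a local system on $Y$.

### 4.2. Chains

A *chain* is a finite sum $C=\sum R_s\,s$ of distinct smooth singular simplices in $Y$, with $R_s$ regular on $s$. A point $z$ of $s$ has level $H_{R_s}(z)$. The level of $C$ is the largest level of its points. For a 3-chain put $\int_CF_\kappa=\sum\int_sR_sF_\kappa\,dz$. By Stokes' theorem this vanishes on boundaries, for large $r$.

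We shall use the uniform estimate $\log|(n)!|=-\Lambda(nh)/h+O(\log r)$ for $0\le n<r$ [DK, Proposition 4.1]. With (3.2) it shows that the terms of $Z(\kappa)$ satisfy
$$|F_\kappa(z)|\le e^{\frac r{4\pi}(\mathcal D(z)+o(1))}.\tag{4.5}$$
Note also that $\mathcal D\to0$ uniformly as $b\to\pm1$.

**Proposition 4.1.** *For every $\delta>0$ there is a 3-chain $C$ such that $\partial C$ has level less than $\delta$ for all $\kappa\in[-1,4]^2$, and for $\kappa\in\Gamma^2\cap[-1,4]^2$,*
$$Z(\kappa)=r^{3/2}\int_CF_\kappa+O(e^{\frac r{4\pi}\delta}).$$

*Proof.* For $\theta\in h\mathbb Z\cap(0,\pi)$, (3.2) shows that $\Phi_\theta(x-\pi)$ is $2\pi$-antiperiodic. Its poles lie in $\Gamma$, with residues $\pm\frac h\pi\Phi_\theta(x)$. The sign depends only on $r$ modulo $4$.

Take $\epsilon>0$ small and let $B=[\epsilon,\pi-\epsilon]+i[-\epsilon,\epsilon]$. Let $C_j$ be the boundary of the rectangle $[-\pi,(2q_j-1)\pi]+i[-2\epsilon,2\epsilon]$. Give it the coefficients in $\mathcal R$ that replace $\Phi_\theta(x_j)$ by

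* $-\Phi_\theta(x_j+\pi)$ on the left side;
* $(-1)^{q_j-1}\Phi_\theta(x_j-(2q_j-1)\pi)$ on the other three sides.

The coefficients of $C_1\times C_2$ are regular for all $\theta\in B$. Indeed, on horizontal sides $\operatorname{Im}(\theta\pm x_j)\neq0$, and on vertical sides the new arguments of $S$ have real part in $(0,\pi)$.

When $e^{ir\theta}=1$, both replacements equal $\Phi_\theta(x_j-\pi)$. Hence
$$\partial(C_1\times C_2)=(e^{ir\theta}-1)E,$$
where $E$ has regular coefficients over $B$, and $\partial E=0$. Let $B'$ consist of the two horizontal sides of $\partial B$, and set
$$C=\frac1{e^{ir\theta}-1}\,B'\times C_1\times C_2+B\times E .$$
The terms $B'\times E$ cancel in $\partial C$, so $\partial C$ lies over the vertical sides of $B$. The coefficients do not depend on $\epsilon$, and $H_R=\mathcal D$ at real points. So the level of $\partial C$ tends to $0$ with $\epsilon$.

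The form $dz$ vanishes on $B\times E$. Close up $B'$ by vertical segments that cross the real axis at points of $\Gamma$ within $h$ of $\epsilon$ and $\pi-\epsilon$. Take residues, first in $\theta$ and then in $x_1,x_2$. This gives a constant times $h^3$ times the sum of $F_\kappa$ over the enclosed lattice points. For small $\epsilon$, the added segments and the omitted lattice points contribute $O(e^{r\delta/8\pi})$, by Lemma 2.1 and (4.5). Rescale $C$ by a constant. ∎

## 5. Geometry of the critical points

### 5.1. Critical point equations

Put $E_j=(1-a_jb)(1-b/a_j)$ and $\mathcal P=E_1E_2+b(1-b)(1+b)^2$. Define
$$X=\{(b,a_1,a_2)\in(\mathbb C^*)^3:\ b\ne\pm1,\ \mathcal P=0\}.$$
On $X$ we have $E_j\neq0$, so we may write $L_j=e^{2iw_j}$. Put
$$K_j=p_jx_j+2q_jw_j,\qquad \ell_j=-\frac{\log|a_j|}{q_j}.$$
The function $K_j$ is well defined modulo $\pi$. Differentiating $V$ gives
$$e^{\partial V/\partial\theta}=-\frac{b(1-b)(1+b)^2}{E_1E_2},\qquad \frac{\partial V}{\partial x_j}\equiv\frac i{q_j}(\kappa_j-K_j)\mod 2\pi i.\tag{5.1}$$
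So $z$ is critical exactly when it lies over a point $\rho\in X$ and $K=\kappa$ for some branches of $w_1,w_2$. It is nondegenerate exactly when $X$ is smooth at $\rho$ and $K=(K_1,K_2)$ is a local coordinate system there. In that case we call $\rho$ *nondegenerate*.

Let $\Sigma\subset X$ be the set where $K_1,K_2$ are real. Let $\Sigma^+\subset\Sigma$ be the set where also $\ell_1,\ell_2\ge0$. The *flips* $a_j\mapsto1/a_j$ preserve $X$ and $\mathcal D$, and negate $K_j$ and $\ell_j$. Bilinearity of $\eta$ and the equation $\mathcal P=0$ give
$$d\mathcal D=\sum_j\eta(a_j,L_j)\ \text{ on }X,\qquad\quad d\mathcal D=-\sum_j\ell_j\,dK_j\ \text{ along }\Sigma.\tag{5.2}$$

Put $\beta=1/b$. Since $E_2=(1-b^2)^2/\big((1+bL_2)(1+b/L_2)\big)$, the equation $\mathcal P=0$ can be rewritten as
$$\beta^2-(a_1+a_1^{-1})\beta+1+a_1+a_1^{-1}+L_2+L_2^{-1}=0.\tag{5.3}$$
The discriminant is not a square, so $X$ is irreducible.

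The curve $\{a_2=1\}\subset X$ is parametrized by
$$\beta=1-\omega+\omega^{-1},\qquad a_1=\frac{1+\omega}{\omega(1-\omega)},\qquad L_1=-\omega^2 .$$
This is the parametrization of Neumann–Reid [NR]. By (5.2), $\mathcal D=2D(\omega)-2D(-\omega)$ on this curve, so $\mathcal D>0$ exactly when $\operatorname{Im}\omega>0$. Let $\rho_0$ be the point $\omega=i$. There $a_1=a_2=1$, $\beta=1-2i$ and $\mathcal D=v_8$. On the upper half-plane, the branch of $K_1$ vanishing at $\rho_0$ is
$$2iK_1=p_1\operatorname{Log}\frac{1+\omega}{i(1-\omega)}+(4q_1-p_1)\operatorname{Log}\frac\omega i .\tag{5.4}$$

**Lemma 5.1.** *Let $\rho\in\Sigma$ satisfy $\mathcal D>0$ and $\ell_j=0$. Then $a_j=L_j=1$, $b$ is not real, and $\rho$ is nondegenerate. Near $\rho$, the curve $\{a_j=1\}$ is a level set of $K_j$.*

*Proof.* Say $j=2$. From $|a_2|=|L_2|=1$ we get $\operatorname{Im}a_2\cdot\operatorname{Im}b=0$.

If $b$ is real, then $E_2$ and hence $E_1$ are real. So each $a_k$ is real or unimodular, and $\mathcal D=0$. If $a_2=-1$, then $\rho$ lies on the connected curve $\beta=a_1+a_1^{-1}-1$, on which $L_1=-a_1^{-2}$. By (5.2), $\mathcal D$ is constant on this curve, and it vanishes at real points. Therefore $a_2=1$, $L_2=1$ and $b\notin\mathbb R$.

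If $a_1\neq\pm1$ then $\partial\mathcal P/\partial a_1\ne0$. Otherwise $\rho=\rho_0$, and $\partial\mathcal P/\partial b\neq0$. In both cases $X$ is smooth at $\rho$ and $dx_2\ne0$. At $\rho$,
$$dK_2=\Big(p_2-2q_2\frac{1+b}{1-b}\Big)dx_2\neq0 .$$
Along the curve $\{a_2=1\}$, (5.4) gives
$$2i\omega\frac{dK_1}{d\omega}=\frac{2p_1}{\beta-1}+4q_1-p_1\neq0 .$$
These two facts prove the remaining assertions. ∎

**Lemma 5.2.** *For $c>c_0$, the set $\mathcal C_c=\{z\in Y:\mathcal D\ge c,\ |g_1|,|g_2|\le1\}$ is compact and misses the walls. In particular $\Sigma\cap\{\mathcal D\ge c\}$ is compact.*

*Proof.* Take a sequence in $\mathcal C_c$ along which $b$ converges in $\mathbb{CP}^1$. After flips, $|a_j|\le1$. The limit of $b$ is not $\pm1$, since $\mathcal D\ge c$.

Suppose the limit lies in $\mathbb C^*$. If $a_j\to0$ along a subsequence, then $L_j\sim-1/b$, and $g_j$ is unbounded because $p_j\ne0$. So $a_j$, and then $L_j$, stays in a compact subset of $\mathbb C^*$, as required.

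Suppose $b\to0$. Then $D(a_jb)\to0$. If $D(b/a_j)\not\to0$, then $b/a_j$ has a non-real limit along a subsequence. In that case $a_j\to0$ and $|L_j|\asymp|a_j|^{-1}$, which forces the excluded slope $2$. So $\mathcal D\to0$, a contradiction.

Suppose $b\to\infty$. Then $D(b/a_j)\to0$. If $D(a_jb)\not\to0$, then likewise $|L_j|\asymp|a_j|\to0$, which forces the slope $-2$. So $\limsup\mathcal D\le c_0$, again a contradiction. ∎

### 5.2. Representations of the Whitehead link group

The group of $\mathcal W$ has the two-bridge presentation
$$\langle A,B\mid AW=WA\rangle,\qquad W=BAB^{-1}A^{-1}B^{-1}AB .$$
The meridians are $A$ and $B$. The first longitude is $WA^{-1}$, and the second is obtained by exchanging $A$ and $B$. We need the well-known character variety in our coordinates.

For $A,B\in\mathrm{SL}_2(\mathbb C)$, let $t_1,t_2,t_3$ be the traces of $A,B,AB$. Put
$$1+\beta=\operatorname{tr}(ABA^{-1}B^{-1})=t_1^2+t_2^2+t_3^2-t_1t_2t_3-2,\qquad G=t_1t_2-(1+\beta)t_3 .$$
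When $A=\mathrm{diag}(e^{ix_1},e^{-ix_1})$, matrix multiplication gives
$$W_{12}=G\,B_{12},\qquad W_{21}=G\,B_{21},\qquad (WA^{-1})_{11}=\frac{a_1-\beta}{a_1\beta-1}=-L_1\ \text{ if }G=0.\tag{5.5}$$
So the irreducible representations are given by $G=0$, $\beta\neq1$. Substituting $t_j=2\cos x_j$ and $t_3=t_1t_2/(1+\beta)$ in the trace identity gives $\mathcal P=0$.

Thus $X$ parametrizes the irreducible representations with $\beta\ne0,\pm1$, up to signs and with a choice of meridian eigenvalues. The $j$-th filling curve has eigenvalue $\pm e^{iK_j}$. These conventions describe $\mathcal W$ and not its mirror image. Indeed, (5.4) gives $|\operatorname{Re}K_1|<\pi$ for the slope $+1$, so that filling is not the figure-eight knot complement.

We use three standard facts about volumes of representations [D, F, KT].

* The differential of the volume is $\pm\sum\eta(a_j,L_j)$. This is Hodgson's formula.
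* If a representation factors through $\pi_1(M)\to\mathrm{PSL}_2(\mathbb C)$, its volume may be computed on $M$.
* The volume of a representation is at most the hyperbolic volume of the manifold.

The points $\rho_0,\bar\rho_0$ are the two discrete faithful representations of the link group. The cusp shape at $\rho_0$ is $-2-2i$, so $\bar\rho_0$ has volume $v_8$. On the curve $\{a_2=1\}$, $\mathcal D$ attains its maximum $v_8$ at $\rho_0$. Hence (5.2) shows that $\mathcal D(\rho)$ is the volume of $\bar\rho$ for all $\rho\in X$.

**Lemma 5.3.** *The conjugate of the holonomy of $M$ is a point $\rho_M\in\Sigma^+$ with $K_j\in\pi\mathbb Z$, $\ell_j>0$ and $\mathcal D=\mathrm{Vol}(M)$. Every point of $X$ with $K_j\in\pi\mathbb Z$ and $\ell_j\ne0$ for $j=1,2$ has $\mathcal D\le\mathrm{Vol}(M)$.*

*Proof.* In the holonomy group of $M$, the elements $A$, $B$ and their commutator are nontrivial, hence loxodromic. So $|a_j|\neq1$ and $\beta\ne0,\pm1$. Flips make $\ell_j>0$.

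For the second assertion, each filling curve has eigenvalue $\pm1$ and commutes with a loxodromic element. So it is trivial in $\mathrm{PSL}_2(\mathbb C)$, and the volume inequality for $M$ applies. ∎

### 5.3. Sister points and logarithms

**Lemma 5.4.** *If $\rho\in X$ and $b<0$, then $|\mathcal D(\rho)|<v_3$.*

*Proof.* We have $\mathcal D=\mathcal D_1+\mathcal D_2$, where $\mathcal D_j=D(a_jb)-D(b/\bar a_j)$. The two arguments lie on one ray, so $|\mathcal D_j|<v_3$. By §2.2, $\mathcal D_j$ has the sign of $-\operatorname{Im}(a_jb)\log|a_j|\log|b|$. This is the sign of $\operatorname{Im}E_j\cdot\log|b|$. Since $E_1E_2=-b(1-b)(1+b)^2>0$, we get $\mathcal D_1\mathcal D_2\le0$. ∎

Exchanging the two roots of (5.3) defines the birational *sister involution* $\rho\mapsto\rho'$:
$$\beta'=a_1+a_1^{-1}-\beta,\qquad (a_1',L_1')=(a_1,\ a_1^{-2}L_1^{-1}),\qquad (a_2',L_2')=(a_2^{-1}L_2^{-1},\ L_2).$$
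It negates $d\mathcal D$, and $\mathcal D$ vanishes at real points. So $\mathcal D(\rho')=-\mathcal D(\rho)$. Exchanging the two components gives a second involution $\rho\mapsto\rho''$.

**Lemma 5.5.** *The functions $a_j$ and $L_j$ have continuous logarithms on $\Sigma^+\cap\{\mathcal D\ge v_3\}$.*

*Proof.* First we check that $\rho'\in X$, that is, $\beta'\ne0,\pm1$. If $\ell_1=0$ then $\beta'=2-\beta$. If $\ell_2=0$ then $(\beta-1)(\beta'-1)=4$. In both cases $\beta'$ is not real, by Lemma 5.1.

Otherwise we use the identity $\beta'(a_2'L_2'-1)=L_2'-a_2'$. If $\beta'\in\{0,\pm1\}$, it makes one of $L_2$, $a_2L_2^2$, $a_2L_2$ unimodular. As $\ell_2\neq0$, the second slope would then be $0$, $1$ or $2$, which is excluded. The same argument applies to $\rho''$. By Lemma 5.4, the functions $b,b',b''$ avoid $(-\infty,0]$, so they have continuous logarithms.

Fix $j$, and let $(a,L)$ be one of the three pairs
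$$(a_j,L_j),\qquad(a_j,\ a_j^{-2}L_j^{-1}),\qquad(a_j^{-1}L_j^{-1},\ L_j).$$
The corresponding $\hat b\in\{b,b',b''\}$ satisfies $\hat b(L-a)=aL-1$. Both $\log|aL|$ and $\log|a/L|$ are constant multiples of $\ell_j\ge0$. So we can rewrite this identity, with fixed choices of signs, as
$$\hat b\,(1-e')=\pm\nu\,(1-e),\qquad e=(aL)^{\pm1},\quad e'=(a/L)^{\pm1},\quad|e|,|e'|\le1,$$
where $\nu\in\{a^{\pm1},L^{\pm1}\}$.

Where $\ell_j>0$, the numbers $e,e'$ are not both $1$, so neither is. Then $\pm\hat b/\nu$ is a quotient of two numbers with positive real part. Where $\ell_j=0$, we have $\nu=1$ and $\hat b\notin\mathbb R$. So $\pm\hat b/\nu$ always avoids $(-\infty,0]$, and $\nu$ has a continuous logarithm.

Thus one member of each pair has a continuous logarithm. If $a_j$ does, the third pair gives one for $L_j$. If $L_j$ does, the second pair gives one for $a_j^2$, and hence for $a_j$. ∎

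### 5.4. The path of cone angles

Let $\Pi=([0,\pi]\times\{0\})\cup(\{\pi\}\times[0,\pi])$.

**Proposition 5.1.** *There is a path $\rho(\kappa)\in\Sigma^+$, $\kappa\in\Pi$, from $\rho_0$ to $\rho_M$, along which $K=\kappa$ for the branches of $x_j,w_j$ vanishing at $\rho_0$. The function $v(\kappa)=\mathcal D(\rho(\kappa))$ decreases along it.*

*Suppose that $\kappa\in\Pi$, $\rho\in X$, $K(\rho)\equiv\kappa$ modulo $\pi$, and $\mathcal D(\rho)\ge v(\kappa)$. Then $\rho$ is nondegenerate, and one of the following holds:*

* *(a) $\rho=\rho(\kappa)$ up to flips;*
* *(b) for some $j$, $0<\kappa_j<\pi$ and $\ell_j(\rho)<0$;*
* *(c) for some $j$, $\kappa_j=\pi$ and $a_j(\rho)=1$.*

*Proof.* **Ascents.** On $\Sigma\cap\{\mathcal D>c_0\}$, the fibers of the algebraic map $(e^{2iK_1},e^{2iK_2})$ are discrete. Indeed, $\mathcal D$ would be constant on an irreducible curve in such a fiber, by (5.2). Lemma 5.2 would then make this affine curve compact, which is impossible. So $K$ is locally a finite holomorphic map there, and real segments can be lifted.

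A *$j$-ascent* from a point of $\Sigma^+\cap\{\mathcal D>c_0\}$ is a path on which $K_j$ decreases at unit speed and the other coordinate of $K$ is constant. It stops when $\ell_j=0$. By (5.2), $\mathcal D$ strictly increases along it, so Lemma 5.2 lets us continue it until it stops. It stops in finite time, since otherwise it would pass through infinitely many points of one fiber inside a compact set. By Lemma 5.1, the other length $\ell_k$ either vanishes identically or stays positive.

A 2-ascent followed by a 1-ascent therefore ends at $\rho_0$. We call the pair $(k_1,k_2)$ of their durations a *label* of the starting point. It is congruent to $K$ modulo $\pi$. A point with $\ell_2=0$ is determined by $k_1$, because its reversed 1-ascent passes only through nondegenerate points.

**Nondegeneracy and uniqueness of labels.** Let
$$\Sigma'=\Sigma^+\cap\{\mathcal D\ge\max(\mathrm{Vol}(M),v_3)\}.$$
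By Lemma 5.5, $K$ has a continuous branch on $\Sigma'$ vanishing at $\rho_0$. So every $j$-ascent from $\rho\in\Sigma'$ has duration $K_j(\rho)$.

In case (II) we also use
$$\Sigma''=\Sigma^+\cap\{\mathcal D\ge\mathrm{Vol}(M),\ K_1\in\pi\mathbb Z,\ \ell_1>0\}.$$
For the slope $5$, (5.4) gives $k_1<3\pi/2$. So $k_1=\pi$ on $\Sigma''$.

Both sets are compact, by Lemmas 5.1 and 5.2. In each of them, all 2-ascents from a given point have the same endpoint.

Suppose one of the sets contains a degenerate point, and choose such a point $\rho$ with $\mathcal D$ maximal. By Lemma 5.1, $\ell_1,\ell_2>0$ there. So $X$ is smooth at $\rho$, and $K$ has local degree $d\ge2$. The points near $\rho$ over $K(\rho)-(0,\epsilon)$ lie on 2-ascents from $\rho$. They have larger volume, so they are nondegenerate, and there are $d$ of them. Thus $\rho$ has two distinct 2-ascents. But their reversals lift the same segment, from the same point, through nondegenerate points, until $\mathcal D$ reaches $\mathcal D(\rho)$. So they coincide, a contradiction.

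Hence all points of both sets are nondegenerate. Each has a unique label and is determined by it. In $\Sigma'$ we can decrease either entry of a label, and in $\Sigma''$ the second entry. Doing so strictly increases $\mathcal D$.

**The label of $\rho_M$.** Its entries are positive multiples of $\pi$. If it were not $(\pi,\pi)$, the point labelled $(\pi,\pi)$ would have volume greater than $\mathrm{Vol}(M)$, contrary to Lemma 5.3. The reversed ascents of $\rho_M$ now give the path $\rho(\kappa)$.

In case (II), $\rho(\pi,0)$ gives the complete structure of the slope $5$ filling of one cusp. This is the figure-eight sister, of volume $2v_3$ [NR]. So the first segment of the path lies in $\Sigma'$.

**Classification.** Let $\rho$ be as in the statement. If (c) holds, then $\rho$ is nondegenerate by Lemma 5.1. Otherwise flips move $\rho$ into $\Sigma'$, or into $\Sigma''$ when (II) holds and $\kappa_1=\pi$. So $\rho$ is nondegenerate.

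Give the entries of the resulting label the signs of $\ell_j(\rho)$. This produces $k\equiv\kappa$ modulo $\pi$. If $|k_j|\ge\kappa_j$ for both $j$, monotonicity of $\mathcal D$ gives (a). Otherwise $|k_j|<\kappa_j$ for some $j$, so $k_j=\kappa_j-\pi$. As (c) fails, this gives (b). ∎

## 6. Asymptotics of the Reshetikhin–Turaev invariants

### 6.1. Deformation of the chain

Fix $\kappa^0\in\Pi$, compute levels at $\kappa^0$, and put $v=v(\kappa^0)>c_0$. Call a chain *low* if its level is less than $v$. We consider 3-chains with low boundary. Two such chains are *equivalent* if they differ by a boundary and a low chain.

By Proposition 5.1 and Lemma 5.2, the critical points of level at least $v$ are nondegenerate and finite in number. For such a point $z$, let $\Delta_z$ be a small disc of steepest descent, with the critical mode as its coefficient.

**Lemma 6.1.** *For each $\lambda\ge v$ there is $\epsilon>0$ with the following property. Every 3-chain with low boundary and level at most $\lambda+\epsilon$ is equivalent to $\sum n_z\Delta_z+C'$, where $z$ runs over the critical points of level $\lambda$, $n_z\in\mathbb C$, and $C'$ has level less than $\lambda$.*

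*Proof.* We shall choose a small time $t$, and then $\epsilon$ small compared with $t$.

**Step 1: a flow common to all modes.** Choose $c_0<c_1<c_2<v$. Let $\chi_1+\chi_2=1$ be a smooth partition of unity subordinate to $\{\mathcal D>c_1\}$ and $\{\mathcal D<c_2\}$. Let $\psi$ be smooth, odd and nondecreasing, with $\psi=1$ on $[1,\infty]$. Consider the vector field
$$-\chi_1\sum_j\psi(g_j)\frac\partial{\partial\operatorname{Re}x_j}-\chi_2\;y\cdot\partial_y .$$

On the support of $\chi_1$ we have $b\ne\pm1$. There $g_j\to\pm\infty$ at the walls $\theta\pm x_j\in\pi\mathbb Z$, so the field is smooth. It has linear growth, so it is complete. Its flow fixes $\operatorname{Re}\theta$ and multiplies $y$ by a positive factor. It crosses a wall only in the direction of decreasing $\operatorname{Re}f$. By $(\ast)$, it carries chains to chains.

By (4.2) and (4.3), along a trajectory,
$$\frac{dH_R}{dt}=-\chi_1\sum_jg_j\psi(g_j)-\chi_2\,(H_R-\mathcal D)$$
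except at isolated times. (While a trajectory stays in a wall, $\chi_1=0$ and that wall's terms in $H_R$ and $\mathcal D$ vanish.)

This derivative is nonpositive when $H_R\ge c_2$. So low chains stay low, and flowing produces an equivalent chain. The derivative is bounded above by a negative constant when $H_R\ge(c_2+v)/2$ and the point is outside $\mathcal C_{c_1}$. Flow for time $t$. For small $\epsilon$, every point that still has level at least $\lambda-\epsilon$ has passed through $\mathcal C_{c_1}$. So it lies within $O(t)$ of this compact set.

**Step 2: local moves.** Let $U$ be a ball as in (4.4), and let $\chi$ be a cutoff function supported in $U$. Subdivide so that the simplices meeting $\operatorname{supp}\chi$ lie in $U$.

Expand their coefficients in the modes of $U$ by geometric series. The expansion of $(1\pm e^{irf})^{-1}$ is fixed by the sign of $\operatorname{Im}f$, which is constant on any simplex where this denominator occurs. No term has higher level than the sum. Discarding all but finitely many terms changes the chain by a low chain. So these simplices contribute $\sum R_mC_m$, where the $C_m$ are ordinary chains.

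Expansion commutes with taking faces. Hence each face in $\partial C_m$ either misses $\operatorname{supp}\chi$ or is low with coefficient $R_m$. We therefore get an equivalent chain by flowing each $C_m$ separately, for time $t$, along
$$-\chi\,\frac{\nabla H_m}{1+|\nabla H_m|},$$
and adding degenerate prisms on the faces that stay fixed. This *move* raises no level and displaces no point by more than $t$.

Choose disjoint Morse balls $U_z$ around the critical points of level $\lambda$. Choose finitely many further balls whose closures avoid these points. Do this so that the interiors of the sets $\{\chi=1\}$ cover $\mathcal C_{c_1}$. Perform one move in each ball, taking the $U_z$ last. In $U_z$, leave the critical mode fixed.

We have $|\nabla H_m|\to\infty$ as $m\to\infty$. So by compactness, $|\nabla H_m|+|H_m-\lambda|$ has a positive lower bound over all the modes that are moved. For small $t$, each point of level at least $\lambda-\epsilon$ left by Step 1 stays in one set $\{\chi=1\}$ during all the moves. For small $\epsilon$, the move in that ball takes it below $\lambda-\epsilon$, unless it belongs to the critical mode of some $U_z$.

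**Step 3: the critical modes.** The critical chain $C_m$ in $U_z$ is now a cycle of the pair $(U_z,\,U_z\cap\{H_m<\lambda\})$. By the holomorphic Morse lemma, the third homology of this pair is generated by the disc $\Delta_z$. ∎

### 6.2. Local asymptotics

A nondegenerate critical point $z$ for $\kappa^0$ continues to a critical point $z(\kappa)$ for nearby $\kappa$. Using a branch of $V_m$ that is critical there, put
$$I_z(\kappa)=\frac{\alpha\,e^{V_m/h}}{\sqrt{\det(-\operatorname{Hess}V)}}\bigg|_{z(\kappa)},\qquad \gamma_j(z)=e^{\partial V/\partial\kappa_j}=e^{i(x_j-\tilde p_j\kappa_j^0)/q_j}.$$
Other choices of lift or branch multiply $I_z$ by a constant.

**Proposition 6.1.** *For each $\kappa^0\in\Pi$ exactly one of the following holds, for some $\epsilon>0$ and uniformly for $\kappa\in\Gamma^2$ near $\kappa^0$.*

1. *$Z(\kappa)=O\big(e^{\frac r{4\pi}(v(\kappa^0)-\epsilon)}\big)$.*
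2. *There are $\lambda\ge v(\kappa^0)$, a nonempty set $\mathcal A$ of critical points of level $\lambda$, and constants $n_z\neq0$, such that*
$$Z(\kappa)=\sum_{z\in\mathcal A}n_zI_z(\kappa)\big(1+O(h)\big)+O\big(e^{\frac r{4\pi}(\lambda-\epsilon)}\big).$$

*In the second case $\lambda$, $\mathcal A$ and the $n_z$ are unique.*

We call the points of $\mathcal A$ *active*. In the first case no point is active.

*Proof.* Take $C$ from Proposition 4.1 with $\delta<v(\kappa^0)$. The level of a fixed chain is continuous in $\kappa$. So if $C$ is equivalent to zero, (4.1) gives (1).

Otherwise let $\lambda\ge v(\kappa^0)$ be the infimum of the levels of the chains equivalent to $C$, and apply Lemma 6.1. Some $n_z$ is nonzero, by the definition of $\lambda$. The saddle point method with parameters, applied to (4.4) on each $\Delta_z$, gives (2).

For uniqueness, choose $\kappa'\in\Gamma^2$ with $\kappa'=\kappa^0+O(h)$. For each fixed $N\in\mathbb Z^2$, (2) gives
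$$Z(\kappa'+hN)=\sum_{z\in\mathcal A}n_zI_z(\kappa')\,\gamma_1(z)^{N_1}\gamma_2(z)^{N_2}+O\big(he^{\frac r{4\pi}\lambda}\big),\tag{6.1}$$
and $|I_z(\kappa')|\asymp e^{\frac r{4\pi}\lambda}$.

The pair $(\gamma_1,\gamma_2)$ determines $z\in Y$. Indeed, it determines $x_j$ modulo $2\pi q_j$, and then $L_j$ by (5.1). If some $a_j\ne\pm1$, then $b=(a_jL_j-1)/(L_j-a_j)$. Otherwise $z$ lies over $\rho_0$, by Lemma 5.1.

Distinct characters of $\mathbb Z^2$ are linearly independent. So (6.1) excludes (1) and determines $\lambda$, $\mathcal A$ and the $n_z$. ∎

### 6.3. The complete structure

Let $\theta_0=\frac12\arctan2+i\tau_0$, with $\tau_0=\frac14\log5$. Then $z_0=(\theta_0,0,0)$ lies over $\rho_0$. It is a critical point of the principal branch of $V$ for $\kappa=0$.

**Lemma 6.2.** *At $\kappa^0=0$ the only active point is $z_0$, and $n_{z_0}=1$ for a suitable square root in $I_{z_0}$.*

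*Proof.* By (6.1), it suffices to prove that $Z(\kappa)=I_{z_0}(0)(1+o(1))$ for $\kappa=O(h)$. We first estimate the sum over $\theta$ in (3.3), for $|x_j|\le\pi$.

For $\theta\ge\pi/2$,
$$\mathcal D\le4\Lambda(\theta-\tfrac\pi2)-2\Lambda(\theta)\le3v_3<v_8 .$$
Near $\theta=0$ and $\theta=\pi/2$, $\mathcal D$ is small. By (4.5) we may therefore restrict to $\delta<\theta<\frac\pi2-\delta$. The terms then vanish unless $|x_j|<\pi/2$.

Write the remaining sum as a clockwise integral against $h^{-1}(1-e^{ir\theta})^{-1}$. Use the rectangle with horizontal sides $\operatorname{Im}\theta=\pm\tau_0$ and vertical sides through points of $\Gamma$ near $\delta$ and $\frac\pi2-\delta$. Let $H$ be the level of $R=1$, and write $\theta=\xi+i\tau$. For real $x_j$, the derivative $\partial H/\partial x_j=-2\log|L_j|$ has the sign of $-\sin2x_j$. So $H$ is largest at $x_1=x_2=0$. There, for $0\le\tau\le\tau_0$,
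$$H(i\tau)=2\pi\tau<2.6,\qquad H(\tfrac\pi2+i\tau)=0,\qquad H(\xi-i\tau)-4\pi\tau=H(\xi+i\tau)-2\tau(\pi-2\xi).$$
The term $-4\pi\tau$ accounts for the kernel in the lower half-plane. On the top side,
$$\partial_\xi H=4\log|2\cos\theta|-6\log|2\sin\theta|-2\tau_0 .$$
This has negative derivative and vanishes at $\theta_0$.

So only the top side matters, and $H$ has a unique maximum $v_8$, at $z_0$. It is nondegenerate, since $\operatorname{Re}\cot\theta_0>0$.

Now sum over $x_1,x_2$, rescaling by $\sqrt h$ around the peaks $x_j=2\pi n_j$, $0\le n_j<q_j$. The terms are dominated by a Gaussian. For $n_1=n_2=0$, the Riemann sum converges to a Gaussian integral and gives $I_{z_0}(0)(1+o(1))$. If $n_j\ne0$, the terms contain the extra factor $e^{-2\pi ip_jn_jx_j/(q_jh)}$. Its sum over any $q_j$ consecutive points of $\Gamma$ is zero, so such a peak contributes $o(I_{z_0}(0))$. ∎

### 6.4. Proof of Theorems 1.1 and 1.2

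We refer to the types (a), (b), (c) of Proposition 5.1.

**No point of type (c) is active.** Suppose $\kappa^0_j=\pi$ and $a_j=1$. Then $x_j=\pi n$ and $w_j\in\pi\mathbb Z$, so $p_jn\equiv1\pmod{2q_j}$. Hence $n\equiv\tilde p_j\pmod{q_j}$ and $\gamma_j=\pm1$. Take $\kappa_j'=\pi$ in (6.1). The left side is odd in $N_j$ by Proposition 3.1, while $\gamma_j^{N_j}$ is even. By independence of characters, the point is not active.

**Active points have level $v(\kappa)$.** Let $\Pi^*\subset\Pi$ be the set where case (2) of Proposition 6.1 holds. It is compact, since case (1) is an open condition.

Let $\kappa^0\in\Pi^*$. The expansion at $\kappa^0$ is also valid around each nearby $\kappa\in\Pi$. By uniqueness, such a $\kappa$ lies in $\Pi^*$ exactly when
$$\max_{z\in\mathcal A}\mathcal D(z(\kappa))\ge v(\kappa).$$
In that case this maximum is $\lambda(\kappa)$. The active points are the $z(\kappa)$ that attain it, with the same constants $n_z$. In particular, $\lambda-v$ is continuous on $\Pi^*$.

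Suppose $\lambda-v$ has a positive maximum, at $\kappa^0$. An active point there is not of type (a) or (c), so it is of type (b). Increase $\kappa_j$ slightly along $\Pi$. By (5.2) the level of this point rises, while $v$ falls. This contradicts maximality. So $\lambda=v$ on $\Pi^*$.

**Continuation.** Consider a continuous branch of critical points over $\rho(\kappa)$, $\kappa\in\Pi$. By the last two paragraphs, it is active on an open and closed subset of $\Pi$, with locally constant coefficient. By Lemma 6.2, the branch starting at $z_0$ is always active, with coefficient $1$. No other such branch is ever active. Let $z_M$ be the endpoint of the active branch, and continue $V$ and $I$ along it. The result is the same for both classes of $r$ modulo $4$.

At $\kappa^0=(\pi,\pi)$, type (b) cannot occur, so all active points are of type (a). Since $|\gamma_j|=e^{-\ell_j/2}$, the only active point with $|\gamma_1|,|\gamma_2|<1$ is $z_M$. Oddness of (6.1) in $N_1$ and $N_2$ now determines the other terms:
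$$Z(\pi+h,\pi+h)=I_{z_M}(\pi,\pi)\,(\gamma_1-\gamma_1^{-1})(\gamma_2-\gamma_2^{-1})\,(1+O(h)).$$
Here $\gamma_j=\gamma_j(z_M)$. The two factors are nonzero because $\ell_j>0$. By Proposition 3.1, and Proposition 8.1 below,
$$\overline{\mathrm{RT}_r(M)}\doteq\overline{\mathrm{Tor}(M)}^{\,-1/2}\,e^{\frac r{4\pi}\cdot2V(z_M)}\,(1+O(h)).\tag{6.2}$$

**The critical value.** Along the branch, $dV=\sum_ji(x_j-\tilde p_j\kappa_j)\,d\kappa_j/q_j$ and $\kappa_j=p_jx_j+2q_jw_j$. Integrating gives
$$2V(z_M)=2V(z_0)+\sum_j\Big(2i\int(x_j\,dw_j-w_j\,dx_j)+\frac{\pi i(x_j-\tilde p_j\pi)}{q_j}\Big).$$
The logarithmic holonomies of the meridian and longitude are $2ix_j$ and $4iw_j$. The formula of Neumann–Zagier and Yoshida [NZ, Y] states that the sum on the right equals $\overline{\mathrm{CV}(M)}-\overline{\mathrm{CV}(S^3\setminus\mathcal W)}$ modulo $\pi^2i$. It holds along any path of representations from the complete structure to that of $M$ which ends with $K=(\pi,\pi)$; see [KK, N].

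So $2V(z_M)-\overline{\mathrm{CV}(M)}$ is independent of the slopes, modulo $\pi^2i$. It vanishes for surgeries on the figure-eight knot, by comparing (6.2) with the expansions of [O2, WY1]. So it always vanishes.

Finally, absorb the factor $e^{\pi in_1r/4}$ hidden in $\doteq$ into the representative of $\mathrm{CV}(M)$, and conjugate (6.2). This proves Theorem 1.1. Theorem 1.2 and Corollary 1.1 follow. ∎

## 7. Further discussion

Conjecture 1.1 for general closed hyperbolic manifolds is not settled here. The deformation in §6.1 uses little beyond the identities (4.2) and (4.3) and the compactness in Lemma 5.2, so it may apply to other state sums. The geometry of the Whitehead link enters mainly through Lemmas 5.1 and 5.5. A natural next case is the Borromean rings, whose fillings include the surgeries on double twist knots with two even twist regions. We have not proved an analogue of Lemma 5.5 there with a volume threshold low enough to cover all fillings.

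## 8. Appendix

**Proposition 8.1.** *At $z_M$,*
$$q_1q_2\,\alpha^{-2}\det(-\operatorname{Hess}V)=\pm4\,\overline{\mathrm{Tor}(M)}\,\prod_j(\gamma_j-\gamma_j^{-1})^2 .$$

*Proof.* Let $\mathbb T$ be the adjoint torsion of the link exterior with respect to the meridians. It is a rational function on $X$, defined up to sign. The core of the $j$-th solid torus has eigenvalues $\pm\gamma_j^{\pm1}$. Porti's change-of-curve and surgery formulas [P] give
$$\overline{\mathrm{Tor}(M)}\prod_j(\gamma_j-\gamma_j^{-1})^2=\pm\,\mathbb T\det\Big(\frac{\partial K_j}{\partial x_k}\Big)\Big|_{\rho_M}.$$
The right side is the torsion with respect to the filling curves. It is regular at $\rho_M$ because $H^*(M;\mathrm{Ad})=0$.

At a generic point of $X$, (5.1) and a Schur complement give
$$q_1q_2\det(-\operatorname{Hess}V)=\pm V_{\theta\theta}\det\Big(\frac{\partial K_j}{\partial x_k}\Big),\qquad \alpha^{-2}V_{\theta\theta}=-\frac2{1+b}\frac{\partial\mathcal P}{\partial b}=-2\frac{\partial G}{\partial t_3}.$$
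Here $G$ is regarded as a polynomial in $t_1,t_2,t_3$. It remains to prove that $\mathbb T=\pm\frac12\,\partial G/\partial t_3$ generically.

We compute with the cochain complex $\mathfrak{sl}_2\to\mathfrak{sl}_2^2\to\mathfrak{sl}_2$ of the presentation in §5.2. The first two terms induce a constant multiple of the volume form $dt_1\,dt_2\,dt_3$ on the characters of the free group [HP].

By (5.5), the differential of the relator is $\Xi\,dG$ for some $\Xi\in\mathfrak{sl}_2$. Let $W'$ be $W$ with $A$ and $B$ exchanged, and let $g=ABAB^{-1}A^{-1}$. In the free group,
$$AWA^{-1}W^{-1}=g\,(B^{-1}W'BW'^{-1})\,g^{-1}.$$
So the two boundary tori pair with 2-cochains through the invariant vectors $P_1$ and $P_2$ given by the traceless parts of $A/\sin x_1$ and $gBg^{-1}/\sin x_2$. These have constant length. Both are orthogonal to $\Xi$, so $[P_1,P_2]=\phi\,\Xi$ for a scalar $\phi$. By the definition of torsion,
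$$\frac{dx_1\,dx_2}{\mathbb T}=\text{const}\cdot\phi\,\frac{dt_1\,dt_2}{\partial G/\partial t_3}.$$

Take $A$ diagonal. Formula (5.5) gives $\Xi_{12}=-2i\sin x_1\cdot a_1L_1B_{12}$. On the other hand, $gBg^{-1}$ is the conjugate of $B^{-1}A^{-1}BAB$ by the diagonal matrix $AW$, whose first entry is $-a_1L_1$. On $G=0$,
$$(B^{-1}A^{-1}BAB)_{12}=-\frac{B_{12}}{a_1L_1},\qquad\text{so}\qquad (gBg^{-1})_{12}=-a_1L_1B_{12}.$$
Comparing entries shows that $\Xi$ is the Lie bracket $[A,gBg^{-1}]$. Hence $\phi=1/(\sin x_1\sin x_2)$. Since $dt_j=-2\sin x_j\,dx_j$, we obtain $\mathbb T=c\,\partial G/\partial t_3$ for a constant $c$.

To find $c$, fill the first cusp with slope $-1$ and keep the second complete. This gives the figure-eight knot complement, at $b=e^{\pi i/3}$. There
$$\frac{\partial G}{\partial t_3}=3-\beta,\qquad\frac{\partial K_1}{\partial x_1}=\frac{5\beta-7}{3-\beta},\qquad(\gamma_1-\gamma_1^{-1})^2=3b-4 .$$
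By the surgery formula, its meridian torsion is $\pm c\,(5\beta-7)/(3b-4)=\pm c\sqrt{-3}$. The known value is $\pm\sqrt{-3}/2$ [P]. So $c=\pm\frac12$. ∎
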